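\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\DeclareMathOperator{\asdim}{asdim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Groups of Finite Asymptotic Dimension and Aspherical Manifolds with no $\cZ$-Boundary.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use HNN-extensions to construct a group $G$ which has a finite two-dimensional classifying space and asymptotic dimension at most three, but no $\cZ$-structure, not even a weak one. This answers two questions of M.~Bestvina in the negative.

We deduce that in every dimension $n\geq 4$ there is a closed aspherical manifold whose universal cover is not inward tame, so that its fundamental group has no weak $\cZ$-structure either. We also show that $G\times\Z$ has a weak $\cZ$-structure but no $\cZ$-structure, and that S.~Weinberger's conjecture on the Higson corona fails for universal covers of finite aspherical complexes.
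\end{abstract}

\tableofcontents

\section{Introduction}

In 1996, M.~Bestvina gave axioms for the boundary of a group (see \cite{Be}). A closed subset $Z$ of a compact metrizable absolute retract $\overline{D}$ is a \textit{$\cZ$-set} if there is a homotopy $H_t$ of $\overline{D}$ such that $H_0=id$ and $H_t(\overline{D})\cap Z=\varnothing$ for $t>0$. The pair $(\overline{D},Z)$ is a \textit{weak $\cZ$-structure} on a group $G$ if, in addition, $G$ acts properly and cocompactly on $D=\overline{D}\setminus Z$. It is a \textit{$\cZ$-structure} if moreover the translates of each compact subset of $D$ have diameters in $\overline D$ tending to zero. Following \cite{Dr06}, we do not require $\overline{D}$ to be finite dimensional. The action is not required to extend to $Z$.

The model case is the Gromov boundary of a hyperbolic group (see \cite{BM}). This boundary determines the asymptotic dimension, by the formula of S.~Buyalo and N.~Lebedeva (see \cite{BL})
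$$\asdim G=\dim\partial G+1.$$
Boundaries and asymptotic dimension also give two different approaches to the Novikov conjecture. The conjecture holds for torsion-free groups with an equivariant $\cZ$-structure (see \cite{CP}, \cite{FL}), and for groups of type $F$ with finite asymptotic dimension (see \cite{Yu}). Here \textit{type $F$} means that the group has a finite classifying space.

The second approach is well suited to HNN-extensions. P.~Tselekidis (see \cite{Ts}) proved that if $H$ is finitely generated and $N\leq H$, then
\begin{equation}\label{eq:hnn}
\asdim H\ast_N\leq\max\{\asdim H,\ \asdim N+1\}.
\end{equation}
He deduced that one relator groups have asymptotic dimension at most two, and used this to describe their boundaries in the hyperbolic case. One would like to have a boundary for all groups of type $F$ which arise from HNN-extensions in this way, hyperbolic or not. This is a special case of the following questions from \cite{Be} (see also \cite{Gu14}, \cite{Gu16}).

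\medskip
\noindent\textbf{Questions (M.~Bestvina).} \textit{Does every group of type $F$ have a $\cZ$-structure? Does it at least have a weak $\cZ$-structure?}
\medskip

There are many positive results. For example, CAT(0) groups, systolic groups and Baumslag-Solitar groups have $\cZ$-structures, and the property passes to free and direct products (see \cite{Be}, \cite{OP}, \cite{GMT}, \cite{Ti}). Torsion-free one relator groups have weak $\cZ$-structures (see \cite{CLQ}). C.~Guilbault proved that every extension of a nontrivial group of type $F$ by a nontrivial group of type $F$ has a weak $\cZ$-structure (see \cite{Gu14}). We know of no earlier counterexample to either question.

In this paper we show that both answers are negative, even for groups of finite asymptotic dimension and even for closed aspherical manifolds. Our main result is the following.

\begin{thm}\label{1.1}
There is a finite aspherical $2$-complex $X$ whose fundamental group $G$ has no weak $\cZ$-structure. The group $G$ is obtained from a countable free group by finitely many HNN-extensions, and $\asdim G\leq 3$.
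\end{thm}

An explicit presentation of $G$ is given in Subsection \ref{ss:one}. The obstruction is easy to state. If two suitable open $2$-cells are removed from the universal cover $E$ of $X$, then the fundamental group of what remains is not finitely generated. It follows that $E$ is not \textit{inward tame}, that is, its neighbourhoods of infinity cannot be deformed into compact sets.

M.~Davis showed in 1983 that the universal cover of a closed aspherical manifold need not be simply connected at infinity (see \cite{Da83}). His examples can still be compactified by adding a $\cZ$-set. It has been asked whether such a universal cover is always inward tame, pseudo-collarable or $\cZ$-compactifiable (see \cite{Gu00}, \cite{Gu16}). Each of the last two properties implies the first.

\begin{thm}\label{1.2}
For every $n\geq 4$ there is a closed aspherical $n$-manifold $M$ whose universal cover is not inward tame. The group $\pi_1(M)$ has finite asymptotic dimension and has no weak $\cZ$-structure.
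\end{thm}

The range of $n$ is optimal, since for $n\leq 3$ the universal cover is $\R^n$ (by geometrization when $n=3$).

The group $G$ carries a second obstruction, which is quantitative. It separates the two questions of Bestvina from each other. We write $\nu E$ for the Higson corona of $E$.

\begin{thm}\label{1.3}
Let $G$ and $E$ be as above. Then:\\
\textbf{(i)} The contractible $2$-complex $E$ carries a nonzero summable $2$-cycle.\\
\textbf{(ii)} The coboundary $\check H^1(\nu E;\Q)\to H^2_c(E;\Q)$ is not onto.\\
\textbf{(iii)} $G\times\Z$ has a weak $\cZ$-structure, but it has no $\cZ$-structure.
\end{thm}

A conjecture of S.~Weinberger predicts that the coboundary in (ii) is onto, in every degree, for uniformly contractible spaces (see \cite{Ro}, \cite{DKU}). There are counterexamples without bounded geometry (see \cite{DFW03}). On the other hand, the version with mod $p$ coefficients holds for universal covers of finite aspherical complexes when the asymptotic dimension is finite (see \cite{DFW08}). Part (ii) shows that the rational version fails in that same class. It does not address the case of manifolds.

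The proofs rest on one construction (Theorem \ref{2.5}). We start with a contractible $2$-complex which is periodic apart from finitely many cells. We place it, with polynomial distortion, in the universal cover of a finite aspherical $2$-complex, and we keep track of the homotopy type of the complement of the exceptional cells.

Several ingredients are classical. The use of stable letters to produce infinitely many relators from one goes back to G.~Higman \cite{Hi}. Rescaled copies of a given complex appear in the groups of M.~Bestvina and N.~Brady \cite{BB} and of I.~Leary \cite{Le}. The closest construction that we know is M.~Sapir's aspherical embedding theorem \cite{Sa}, which he also combines with the reflection trick of Davis. Obstructions coming from the size of cochains were used by A.~Dranishnikov in \cite{Dr09}.

\section{Aspherical complexes from HNN-extensions.}

All complexes are CW complexes, and $\widetilde{K}$ is the universal cover of $K$. We will often use that a contractible complex deformation retracts onto each of its contractible subcomplexes.

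Let $K$ be a complex with one vertex, let $A$ be a subcomplex, and let $h$ be a cellular homeomorphism of $A$. To \textit{attach the cylinder of $(A,h)$} to $K$ is to glue in $A\times[0,1]$, identifying $(a,0)$ with $h(a)$ and $(a,1)$ with $a$. This creates one new edge $t$. For a cell $c$ of $A$ we denote the cell $c\times(0,1)$ by $c\times t$.

\begin{lem}\label{2.1}
Let $K$ be an aspherical complex with one vertex. Let $K'$ be obtained by attaching the cylinders of finitely many pairs $(A_j,h_j)$, where each $A_j$ is aspherical and $\pi_1$-injective in $K$. Then:\\
\textbf{(i)} $K'$ is aspherical, and $\pi_1(K')$ is the multiple HNN-extension of $\pi_1(K)$ over the subgroups $\pi_1(A_j)$.\\
\textbf{(ii)} Fix a copy of $\widetilde K$ in $\widetilde{K'}$. If $O\subseteq\widetilde K$ is a union of open cells which misses the preimages of the $A_j$, then $\widetilde{K'}\setminus O$ deformation retracts onto $\widetilde K\setminus O$.
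\end{lem}

\begin{proof}
The complex $K'$ is a graph of aspherical spaces with $\pi_1$-injective edge maps. So $\widetilde{K'}$ is a tree of contractible spaces, and (i) follows (see \cite[Section 1.B]{Ha}).

Consider an edge of the Bass-Serre tree at the vertex corresponding to $\widetilde K$. It determines a branch of $\widetilde{K'}$, consisting of a cylinder $\widetilde{A_j}\times[0,1]$ and everything beyond it. The branch is contractible, and it meets $\widetilde K$ in a copy of $\widetilde{A_j}$, which is also contractible. Hence the branch deformation retracts onto this copy. Distinct branches meet only inside $\widetilde K$, and no branch meets $O$. Performing all these deformations at once gives (ii).
\end{proof}

\textit{Periodic presentations.} Let $R$ be a word of length $m\geq1$ in the letters $a_0,\ldots,a_d$ and their inverses, where $d\geq 1$. For $k\in\Z$, let $R_k$ be obtained from $R$ by adding $k$ to all subscripts. We denote by $Y^\circ$ the presentation complex of
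$$Q=\langle\, a_k\ (k\in\Z)\mid R_k\ (k\in\Z)\,\rangle .$$
Let $Y$ be obtained from $Y^\circ$ by attaching discs $\sigma_0,\ldots,\sigma_{d-1}$ along the loops $a_0,\ldots,a_{d-1}$. We call these discs the \textit{caps}. We say that $R$ is \textit{admissible} if $Y$ is contractible. From now on $R$ is admissible.

\medskip
\textit{The complex $W$.} We subdivide $Y^\circ$ as follows. First we add the midpoint of each edge $a_k$ and write $a_k=u_kv_k^{-1}$, where $u_k$ and $v_k$ run from the old vertex to the midpoint. Without cancelling, this turns $R_k$ into a word
$$\ell_0(k)\,\ell_1(k)\cdots\ell_{2m-1}(k)$$
in the letters $u_j^{\pm1},v_j^{\pm1}$. Next we add the centre of the disc $R_k$. For $s\in\Z/2m$ we join the centre to the start of the side $\ell_s(k)$ by an edge $x_s(k)$. The disc is now divided into $2m$ triangles
$$T_s(k):\quad x_s(k)\,\ell_s(k)=x_{s+1}(k).$$
The interiors of the caps are not subdivided.

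Let $W$ be obtained from the subdivided complex $Y$ by identifying all its vertices, and let $P=\pi_1(W)$.

We set $I=\Z/2m\sqcup\{u,v\}$, $x_u(k)=u_k$ and $x_v(k)=v_k$. Thus the edges of $W$ are the $x_i(k)$ with $i\in I$ and $k\in\Z$. The sides of $T_s(k)$ have three distinct indices, which do not depend on $k$, namely $s$, $s+1$ and one of $u,v$. We denote this set of three indices by $I_s$. We will use the following subcomplexes of $W$:
\begin{itemize}
\item for $i\in I$, the rose $A_i$ formed by the edges $x_i(k)$, $k\in\Z$;
\item for $s\in\Z/2m$, the union $W_s$ of the roses $A_i$, $i\in I_s$, and the triangles $T_s(k)$, $k\in\Z$.
\end{itemize}

\begin{lem}\label{2.2}
\textbf{(i)} $W$ is aspherical. Its universal cover contains a copy of $Y$, and if $O$ is the union of the $d$ open caps of this copy, then $\widetilde W\setminus O$ deformation retracts onto $Y^\circ$.\\
\textbf{(ii)} $P$ is free, and each $A_i$ is $\pi_1$-injective in $W$.\\
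\textbf{(iii)} Each $W_s$ is aspherical, and $\pi_1(W_s)\to P$ is an isomorphism.
\end{lem}

\begin{proof}
(i) The complex $W$ is obtained by identifying vertices of the simply connected complex $Y$. So $\widetilde W$ is a union of copies of $Y$, glued at vertices in the pattern of a tree. As $Y$ is contractible, so is $\widetilde W$. For the same reason, the part of $\widetilde W$ which hangs off a given copy of $Y$ at a given vertex is contractible, and so it deformation retracts onto that vertex.

(ii) In the presentation of $P$ given by $W$, use the triangles to eliminate the generators $x_s(k)$ with $s\neq0$. Then replace the generator $v_k$ by $a_k=u_kv_k^{-1}$. We obtain
$$P=\pi_1(Y)\ast\langle\, u_k,\ x_0(k)\ (k\in\Z)\mid\ \rangle .$$
Since $\pi_1(Y)=1$, the group $P$ is free on the $u_k$ and the $x_0(k)$, and $v_k=u_k$ in $P$.

It follows that $x_s(k)=x_0(k)$ in $P$ if $s$ is even. If $s$ is odd, then $x_s(k)=x_0(k)u_{k+j}$ for some $j$ which depends only on $s$. In both cases
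\begin{equation}\label{eq:basis}
\{\,x_s(k),\ u_k\mid k\in\Z\,\}\ \text{ is a free basis of }P.
\end{equation}
In particular the edges of each $A_i$ form part of a free basis.

(iii) In $W_s$, the edge $x_{s+1}(k)$ is a free face of $T_s(k)$. So $W_s$ collapses onto one of the roses $A_s\cup A_u$ and $A_s\cup A_v$. Now apply (\ref{eq:basis}).
\end{proof}

\textit{The complexes $X_1$ and $X_2$.} The shift $k\mapsto k+1$ is a cellular homeomorphism of each $A_i$. Let $X_1$ be obtained from $W$ by attaching the cylinders of these shifts, one for each $i\in I$. The new edges are denoted by $y_i$, and the new $2$-cells are
$$S_i(k):\quad y_i\,x_i(k)\,y_i^{-1}=x_i(k+1).$$

Let $B_s\subseteq X_1$ be the union of $W_s$ and the three cylinders with $i\in I_s$. The shift is a cellular homeomorphism of $B_s$ which fixes the edges $y_i$. Let $X_2$ be obtained from $X_1$ by attaching the cylinders of these shifts, one for each $s\in\Z/2m$. The new edges are denoted by $t_s$. The new $2$-cells are
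$$[t_s,y_i]=1\qquad\text{and}\qquad C_{s,i}(k):\quad t_s\,x_i(k)\,t_s^{-1}=x_i(k+1)\qquad(i\in I_s).$$
The new $3$-cells are $S_i(k)\times t_s$, for $i\in I_s$, and $T_s(k)\times t_s$.

\begin{lem}\label{2.3}
$X_2$ is aspherical, and $\widetilde{X_2}\setminus O$ deformation retracts onto $Y^\circ$.
\end{lem}

\begin{proof}
By Lemma \ref{2.2}, we may apply Lemma \ref{2.1} to the pairs $W\subseteq X_1$ and $W_s\subseteq B_s$. So $X_1$ and $B_s$ are aspherical. Moreover, $\pi_1(B_s)$ is the HNN-extension of $P$ with stable letters $y_i$, $i\in I_s$. The group $\pi_1(X_1)$ is obtained from it by further HNN-extensions, so $B_s$ is $\pi_1$-injective in $X_1$.

Hence Lemma \ref{2.1} also applies to $X_1\subseteq X_2$. No $A_i$ and no $B_s$ contains a cap. So each of the spaces
$$\widetilde{X_2}\setminus O\ \supseteq\ \widetilde{X_1}\setminus O\ \supseteq\ \widetilde W\setminus O\ \supseteq\ Y^\circ$$
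deformation retracts onto the next.
\end{proof}

\textit{The finite complex $X$.} Let $X$ be the subcomplex of $X_2$ which consists of the vertex and the following cells:
\begin{itemize}
\item the edges $y_i$, $t_s$, and $x_i(k)$ for $0\leq k\leq d$;
\item the $2$-cells $[t_s,y_i]$, $C_{s,i}(0)$, $T_s(0)$, and $S_i(k)$ for $0\leq k<d$;
\item the $d$ caps.
\end{itemize}
This is a finite $2$-complex. We denote by $X^\circ$ and $X_2^\circ$ the complexes obtained from $X$ and $X_2$ by deleting the open caps.

An \textit{elementary expansion} along a pair $(c,c')$ adds a cell $c$ and then a cell $c'$ of one dimension higher, whose attaching map runs over $c$ exactly once. The enlarged complex deformation retracts onto the original one.

\begin{lem}\label{2.4}
$X_2^\circ$ deformation retracts onto $X^\circ$.
\end{lem}

\begin{proof}
We pass from $X^\circ$ to $X_2^\circ$ by three sequences of elementary expansions. In each sequence the pairs are added in order of increasing $|k|$.

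\textbf{Step 1:} We add $(x_i(k+1),S_i(k))$ for $k\geq d$, and $(x_i(k),S_i(k))$ for $k<0$. After this step all edges and all the cells $S_i(k)$ are present.

\textbf{Step 2:} The six faces of the cube $S_i(k)\times t_s$ are $S_i(k)$, $S_i(k+1)$, $C_{s,i}(k)$, $C_{s,i}(k+1)$ and two copies of $[t_s,y_i]$. We add this cube together with $C_{s,i}(k+1)$ if $k\geq0$, and together with $C_{s,i}(k)$ if $k<0$. After this step all the cells $C_{s,i}(k)$ are present.

\textbf{Step 3:} The five faces of the prism $T_s(k)\times t_s$ are $T_s(k)$, $T_s(k+1)$ and three cells $C_{s,i}(k')$ with $k\leq k'\leq k+d$. We add this prism together with $T_s(k+1)$ if $k\geq0$, and together with $T_s(k)$ if $k<0$.

Every cell of $X_2^\circ$ outside $X^\circ$ has now been added exactly once. Each step is an increasing union of homotopy equivalences. So the inclusion $X^\circ\subseteq X_2^\circ$ is a homotopy equivalence of complexes, and the lemma follows.
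\end{proof}

For a cellular chain $c$, we denote by $\|c\|$ the sum of the absolute values of its coefficients. In part (iii) below, $Y$ has its original cell structure, with edges $a_k$ and $2$-cells $R_k$, $\sigma_j$.

\begin{thm}\label{2.5}
Let $R$ be admissible, let $G=\pi_1(X)$ and $E=\widetilde X$. Then:\\
\textbf{(i)} $X$ is aspherical. The group $G$ is obtained from a countable free group by finitely many HNN-extensions, and $\asdim G\leq3$.\\
\textbf{(ii)} Let $O$ be the union of the open lifts $\tilde\sigma_0,\ldots,\tilde\sigma_{d-1}$ of the caps at a vertex of $E$. There is a homotopy equivalence $E\setminus O\to Y^\circ$ which takes the boundary loop of $\tilde\sigma_j$ to $a_j$.\\
\textbf{(iii)} There are a chain map $\theta:C_*(Y)\to C_*(E)$ and a constant $L$ such that $\theta(\sigma_j)=\tilde\sigma_j$, no lift of a cap occurs in any $\theta(R_k)$, and
$$\|\theta(a_k)\|\leq L(|k|+1),\qquad\|\theta(R_k)\|\leq L(k^2+1).$$
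\end{thm}

\begin{proof}
Extend the deformation retraction of Lemma \ref{2.4} by the identity on the caps, and lift it to $\widetilde{X_2}$. We get a deformation retraction of $\widetilde{X_2}$ onto $E$ which restricts to a deformation retraction of $\widetilde{X_2}\setminus O$ onto $E\setminus O$. Together with Lemma \ref{2.3}, this proves (ii) and shows that $X$ is aspherical with $G=\pi_1(X_2)$.

To bound the asymptotic dimension, embed $P$ in the free group $F_2$. Then $\pi_1(X_1)$ embeds in the multiple HNN-extension of $F_2$ over the same free subgroups. By (\ref{eq:hnn}), $\asdim\pi_1(X_1)\leq2$. The group $\pi_1(X_1)$ is generated by the finitely many elements $x_i(0),y_i$, and $G$ is obtained from it by finitely many HNN-extensions over subgroups of $\pi_1(X_1)$. Applying (\ref{eq:hnn}) again, we get $\asdim G\leq3$.

For (iii), we define an equivariant chain map $\rho:C_*(\widetilde{X_2})\to C_*(E)$ by following the expansions of Lemma \ref{2.4}. It is the identity on $C_*(E)$. If $(c,c')$ is a lifted expansion, oriented so that $\partial c'=c-b$ with $b$ made of earlier cells, then we set $\rho(c')=0$ and $\rho(c)=\rho(b)$. The norm $\|\rho(c)\|$ depends only on the image of $c$ in $X_2$.

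Step 1 gives $\|\rho(x_i(k))\|\leq2|k|+1$ and $\|\rho(S_i(k))\|\leq1$. Step 2 then gives $\|\rho(C_{s,i}(k))\|\leq4|k|+1$. By Step 3, the norms of $\rho(T_s(k))$ and $\rho(T_s(k+1))$ differ by at most $3(4|k|+4d+1)$, so they grow at most quadratically. No cap is a face of a cell used in these steps. We take $\theta$ to be the composition of subdivision, the inclusion $Y\subseteq\widetilde{X_2}$ and $\rho$.
\end{proof}

\subsection{An example from a one relator group.}\label{ss:one}

For the rest of the paper we take $d=2$ and
$$R=a_0^2\,a_1\,a_0^{-1}a_2^{-1}.$$
If we write $a_k=\tau^ka\tau^{-k}$, then $Q$ is the kernel of the exponent sum of $\tau$ in the one relator group $\langle a,\tau\mid R\rangle$.

\begin{lem}\label{2.6}
The word $R$ is admissible. The subgroups $Q_k=\langle a_k,a_{k+1}\rangle$ of $Q$ are free of rank two, and $Q$ is the union of the strictly increasing chain
$$Q_0\subsetneq Q_{-1}\subsetneq Q_{-2}\subsetneq\cdots.$$
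In particular, $Q$ is not finitely generated.
\end{lem}

\begin{proof}
If $a_{k+1}=1$, then the relation $R_k$ says that $a_k=a_{k+2}$. Starting from $a_0=a_1=1$ and using induction in both directions, we see that $\pi_1(Y)=1$.

The cellular boundary of $R_k$ is $a_k+a_{k+1}-a_{k+2}$. Consider a finite $2$-cycle of $Y$. If it involves some $R_k$ with $k\geq0$, then for the largest such $k$ the edge $a_{k+2}$ cannot cancel. If it involves some $R_k$ with $k<0$, then for the smallest such $k$ the edge $a_k$ cannot cancel. So it involves only the caps, and hence it is zero. Thus $H_2(Y)=0$, and $Y$ is contractible.

The group $\langle a_j\ (j\geq k)\mid R_j\ (j\geq k)\rangle$ is free on $a_k,a_{k+1}$, and $Q$ is the direct limit of these groups as $k\to-\infty$. Each map in the direct system is a copy of the endomorphism
$$\phi:F(a,b)\to F(a,b),\qquad a\mapsto b,\quad b\mapsto a^2ba^{-1}.$$
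The two images do not commute, so $\phi$ is injective. Let $a$ and $b$ act on $\{0,1,2\}$ from the right, as the permutations $(0\,1\,2)$ and $(1\,2)$. Both $b$ and $a^2ba^{-1}$ fix $0$, while $a$ does not. So $\phi$ is not onto.
\end{proof}

From now on $X$, $E$ and $G$ are given by Theorem \ref{2.5} for this word. We record a presentation of $G$. Here $I=\Z/10\sqcup\{u,v\}$. Write $u_k=y_u^kx_uy_u^{-k}$ and $v_k=y_v^kx_vy_v^{-k}$, and let $\ell_0,\ldots,\ell_9$ be
$$u_0,\ v_0^{-1},\ u_0,\ v_0^{-1},\ u_1,\ v_1^{-1},\ v_0,\ u_0^{-1},\ v_2,\ u_2^{-1}.$$
The set $I_s$ consists of $s$, $s+1$ and the letter $u$ or $v$ which names $\ell_s$. Then $G$ has the $34$ generators $x_i,y_i$ $(i\in I)$ and $t_s$ $(s\in\Z/10)$, and the $72$ relations
\begin{gather*}
[t_s,y_i]=1,\qquad t_sx_it_s^{-1}=y_ix_iy_i^{-1}\qquad(s\in\Z/10,\ i\in I_s),\\
x_s\ell_s=x_{s+1}\quad(s\in\Z/10),\qquad u_0=v_0,\qquad u_1=v_1.
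\end{gather*}

\section{Groups with no weak $\cZ$-structure.}

We call a locally compact space $D$ \textit{inward tame} if for every compact $C\subseteq D$ there is a compact $C'\supseteq C$ such that the inclusion $D\setminus C'\to D\setminus C$ is homotopic to a map into a compact subset of $D\setminus C$.

The following lemma is standard (see \cite{Gu16}). We include the short proof.

\begin{lem}\label{3.1}
Let $K$ be a finite aspherical complex such that $\pi_1(K)$ has a weak $\cZ$-structure. Then $\widetilde K$ is inward tame.
\end{lem}

\begin{proof}
Let $(\overline D,Z)$ be the weak $\cZ$-structure, and let $H_t$ be the homotopy from the definition of a $\cZ$-set.

\textbf{Claim:} $D$ is inward tame.\\
\textit{Proof of claim:} Let $C\subseteq D$ be compact, and let $C'$ be a compact neighbourhood of $C$ in $D$. The compact set $B=\overline D\setminus\mathrm{int}\,C'$ misses $C$. So there is $\epsilon>0$ such that $H_t(B)$ misses $C$ for all $t\leq\epsilon$. Then $H_t$, $0\leq t\leq\epsilon$, moves $D\setminus C'$ inside $D\setminus C$ into the compact set $H_\epsilon(B)\subseteq D\setminus C$. This proves the claim.

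The homotopy $H_t$ also shows that $D\subseteq\overline D$ is a homotopy equivalence, so $D$ is a contractible ANR. The group $\pi_1(K)$ is torsion-free, so it acts freely on $D$. The quotient is a compact aspherical ANR, and hence it is homotopy equivalent to $K$. A homotopy equivalence of compact spaces lifts to a proper homotopy equivalence of the universal covers. Thus we have equivariant proper maps $f:\widetilde K\to D$ and $g:D\to\widetilde K$ which are inverse up to proper homotopy.

Let $C\subseteq\widetilde K$ be compact. Apply the claim to $g^{-1}(C)$ to obtain a compact set $C''\subseteq D$. Choose a compact set $C'\supseteq f^{-1}(C'')$ so large that the proper homotopy from $id$ to $gf$ keeps $\widetilde K\setminus C'$ away from $C$. On $\widetilde K\setminus C'$ we first use this homotopy. We then use the homotopy of $D\setminus C''$, composed with $f$ and $g$. The whole homotopy avoids $C$, and it ends in a compact subset of $\widetilde K\setminus C$.
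\end{proof}

\begin{lem}\label{3.2}
Let $D$ be an inward tame locally finite complex, and let $U$ be a connected subcomplex which contains all but finitely many cells. Then $\pi_1(U)$ is finitely generated.
\end{lem}

\begin{proof}
Let $C$ be the closure of $D\setminus U$, and let $C'$ be as in the definition. By local finiteness, there is a subcomplex $U'\subseteq D\setminus C'$ which contains all but finitely many cells. The inclusion $U'\to U$ is homotopic to a map into a compact set. By the homotopy extension property, this homotopy extends to a homotopy of $U$ which starts at the identity.

Only finitely many cells of $U$ lie outside $U'$. So the final map takes all of $U$ into a finite connected subcomplex. The fundamental group of this subcomplex maps onto $\pi_1(U)$.
\end{proof}

Together with Theorem \ref{2.5}(i), the next statement proves Theorem \ref{1.1}.

\begin{thm}\label{3.3}
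$E$ is not inward tame, and $G$ has no weak $\cZ$-structure.
\end{thm}

\begin{proof}
The subcomplex $E\setminus O$ contains all but two cells of $E$. By Theorem \ref{2.5}(ii) it is connected, with fundamental group $Q$. By Lemma \ref{2.6} this group is not finitely generated. Now apply Lemmas \ref{3.2} and \ref{3.1}.
\end{proof}

\subsection{Closed aspherical manifolds.}

In a manifold of dimension at least three, removing a ball does not change the fundamental group. So we let a contractible manifold with non-simply connected boundary take over the role of the two caps. We work in the PL category.

We use the reflection trick in the following form (see \cite{Da83} and \cite[Sections 8.1 and 11.1]{Da08}). Let $N$ be a compact aspherical $n$-manifold, with a flag triangulation of its boundary. Finitely many copies of $N$ can be glued to form a closed aspherical $n$-manifold $M$ with the following properties.
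\begin{itemize}
\item $\widetilde M$ is a union of copies $w\widetilde N$ of $\widetilde N$, called \textit{chambers}. They are indexed by the elements $w$ of a right-angled Coxeter group.
\item For $w\neq1$, the chamber $w\widetilde N$ meets the union of the chambers of smaller word length in an $(n-1)$-disc in its boundary.
\item Distinct chambers of equal word length meet only inside the union of the chambers of smaller word length.
\end{itemize}
G.~Bell and A.~Dranishnikov proved that if $\pi_1(N)$ has finite asymptotic dimension, then so does $\pi_1(M)$ (see \cite{BD01}).

\begin{thm}\label{3.4}
For every $n\geq 4$ there is a closed aspherical $n$-manifold $M$ such that $\widetilde M$ is not inward tame. The group $\pi_1(M)$ has finite asymptotic dimension and has no weak $\cZ$-structure.
\end{thm}

\begin{proof}
There is a compact contractible $n$-manifold whose boundary is not simply connected (see \cite{Ma} for $n=4$ and \cite{Ne} for $n\geq5$). Let $V$ be the boundary connected sum of three copies of it, and let $\Sigma=\partial V$. Then $V$ is contractible, and $\Lambda=\pi_1(\Sigma)$ is a free product of three nontrivial groups. So there are $\alpha_0,\alpha_1\in\Lambda$ which freely generate a free subgroup.

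Attach to $\Sigma\times[0,1]$, along $\Sigma\times1$, one orientable $1$-handle for each edge of $X$. The new boundary component has fundamental group $\Lambda\ast\pi_1(X^{(1)})$. On it we attach one $2$-handle for each $2$-cell of $X$. For a cell of $X^\circ$, the attaching circle represents the boundary word of that cell. For the cap $\sigma_j$, $j=0,1$, the attaching circle represents
$$a_j\alpha_j^{-1}=u_jv_j^{-1}\alpha_j^{-1}.$$
The boundary component is orientable and has dimension at least three, so these circles can be chosen disjoint, embedded and framed. Call the result $N^\circ$. Let $N$ be obtained by gluing $V$ to $N^\circ$ along $\Sigma\times0$.

Relative to $\Sigma$, the manifold $N^\circ$ is homotopy equivalent to the complex
\begin{equation}\label{eq:model}
(\Sigma\vee X^\circ)\ \cup\ \text{two $2$-cells attached along }a_0\alpha_0^{-1},\ a_1\alpha_1^{-1}.
\end{equation}
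If we glue $V$ to this complex and then collapse $V$ to a point, we get $X$. So $N$ is aspherical, with fundamental group $G$. Let $M$ be obtained from $N$ by the reflection trick. Then $\asdim\pi_1(M)<\infty$. Let $V_1$ be a lift of $V$ to the base chamber $\widetilde N$.

\textbf{Claim 1:} $\pi_1(\widetilde N\setminus\mathrm{int}\,V_1)$ is not finitely generated.\\
\textit{Proof of claim 1:} We compute in the model given by (\ref{eq:model}). Its universal cover, after $V$ has been glued in, has the following description. Take the preimage of $X^\circ$ in $E$. At each vertex $g$ attach a copy $V_g$ of $V$. Then attach two $2$-cells at $g$, along the loops $a_j$ based at $g$ followed by the loops $\alpha_j^{-1}$ in $\partial V_g$.

We remove the interior of $V_1$, and we collapse each $V_g$ with $g\neq1$ to a point. The collapse is a homotopy equivalence, and it restores the original caps at all vertices $g\neq1$. So $\widetilde N\setminus\mathrm{int}\,V_1$ is homotopy equivalent to $\Sigma\vee(E\setminus O)$ with two $2$-cells attached along the loops $a_j\alpha_j^{-1}$.

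By Theorem \ref{2.5}(ii), its fundamental group is the amalgamated product $Q\ast_{Q_0}\Lambda$, where $Q_0=\langle a_0,a_1\rangle$ is identified with $\langle\alpha_0,\alpha_1\rangle$. By Lemma \ref{2.6} and the normal form theorem, this group is the union of the strictly increasing chain of subgroups $Q_{-k}\ast_{Q_0}\Lambda$, $k\geq0$. This proves the claim.

\textbf{Claim 2:} The inclusion $\widetilde N\setminus\mathrm{int}\,V_1\subseteq\widetilde M\setminus\mathrm{int}\,V_1$ is a homotopy equivalence.\\
\textit{Proof of claim 2:} Let $U_r$ be the union of the chambers of word length at most $r$, with $\mathrm{int}\,V_1$ removed. A chamber of length $r+1$ is contractible and meets $U_r$ in a disc, so it deformation retracts onto that disc. Two such chambers meet only inside $U_r$. Hence $U_{r+1}$ deformation retracts onto $U_r$. Since $\widetilde M\setminus\mathrm{int}\,V_1$ is the increasing union of the $U_r$, the claim follows.

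Triangulate $M$ so that $V$ is a subcomplex. By the two claims and Lemma \ref{3.2}, $\widetilde M$ is not inward tame. By Lemma \ref{3.1}, $\pi_1(M)$ has no weak $\cZ$-structure.
\end{proof}

\section{Summable cycles and the Higson corona.}

In this section we prove Theorem \ref{1.3}. Let $D$ be the universal cover of a finite complex. A real cellular chain $z$ of $D$, possibly of infinite support, is \textit{summable} if $\|z\|<\infty$. The boundary operator is bounded for this norm. So for every bounded cochain $\beta$ and every summable chain $z$ we have
\begin{equation}\label{eq:stokes}
\langle\delta\beta,z\rangle=\langle\beta,\partial z\rangle .
\end{equation}

\begin{prop}\label{4.1}
$E$ carries a summable $2$-cycle $z$ whose coefficient on $\tilde\sigma_0$ is $1$.
\end{prop}

\begin{proof}
Let $\lambda=(\sqrt5-1)/2$, so that $0<\lambda<1$ and $\lambda^2+\lambda=1$. We set
$$z=\tilde\sigma_0+(1+\lambda)\tilde\sigma_1-\sum_{k\geq0}\lambda^k\,\theta(R_k).$$
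By Theorem \ref{2.5}(iii), the series converges absolutely and does not involve $\tilde\sigma_0$. Its boundary is the absolutely convergent series
$$\sum_{k\geq0}\lambda^k\big(\theta(a_k)+\theta(a_{k+1})-\theta(a_{k+2})\big).$$
For $j\geq2$, the total coefficient of $\theta(a_j)$ here is $\lambda^j+\lambda^{j-1}-\lambda^{j-2}=0$. So the sum is $\theta(a_0)+(1+\lambda)\theta(a_1)$, which is the boundary of $\tilde\sigma_0+(1+\lambda)\tilde\sigma_1$. Hence $\partial z=0$.
\end{proof}

We recall the \textit{Higson compactification} $hD=D\cup\nu D$. A bounded continuous function on $D$ extends to $hD$ if and only if its oscillation on the translates of each compact set tends to zero at infinity. There is an exact sequence
\begin{equation}\label{eq:exact}
\check H^{k-1}(\nu D)\longrightarrow H^k_c(D)\longrightarrow\check H^k(hD).
\end{equation}
For a cell $\sigma$ of top dimension, we denote by $\sigma^*$ the cocycle which is $1$ on $\sigma$ and $0$ on all other cells.

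\begin{lem}\label{4.2}
Let $D$ be $E$ or $E\times\R$, the latter with the product cell structure. Let $k=\dim D$, and let $\sigma$ be an open $k$-cell. Suppose that the class of $\sigma^*$ maps to zero in $\check H^k(hD;\R)$. Then $\sigma^*=\delta\beta$ for a real cochain $\beta$ which tends to zero at infinity.
\end{lem}

\begin{proof}
Let $U=D\setminus\sigma$ and $\overline U=hD\setminus\sigma$. The group $\check H^k(hD,\overline U;\R)\cong\R$ is generated by $\sigma^*$. By the exact sequence of this pair, there is a class $\xi\in\check H^{k-1}(\overline U;\R)$ whose value on the cycle $\partial\sigma$ is $1$.

Since $\overline U$ is compact, $\xi$ is pulled back by a map $j:\overline U\to\Pi$ to a finite simplicial complex. Embed $\Pi$ in a Euclidean space, and choose an open neighbourhood $\Omega$ which retracts onto $\Pi$. Then $\xi=j^*[\eta]$ for a closed $(k-1)$-form $\eta$ on $\Omega$. After shrinking $\Omega$, we may assume that $\eta$ is bounded.

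Choose a triangulation of $D$ which subdivides the cells and is invariant under deck transformations. As $j$ is continuous on $\overline U$, the diameter of $j(\Delta)$ tends to zero as the simplex $\Delta$ of $U$ goes to infinity. So after subdividing finitely many simplices further, the convex hull of every $j(\Delta)$ lies in $\Omega$. Let $j':U\to\Omega$ be the map which agrees with $j$ on the vertices and is affine on each simplex. It is homotopic to $j|_U$ in $\Omega$.

For a $(k-1)$-cell $c$ of $D$, let $\beta(c)$ be the integral of $\eta$ over $j'(c)$. For a $k$-cell $c'$, the number $\delta\beta(c')$ is the value of $\xi$ on $\partial c'$. This is $1$ if $c'=\sigma$. Otherwise it is $0$, because $c'$ lies in $U$. Thus $\delta\beta=\sigma^*$.

Finally, the $(k-1)$-cells consist of boundedly many simplices, and the images of these are affine simplices whose diameters tend to zero at infinity. Since $k-1\geq1$ and $\eta$ is bounded, $\beta$ tends to zero at infinity.
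\end{proof}

\begin{thm}\label{4.3}
The coboundary $\check H^1(\nu E;\Q)\to H^2_c(E;\Q)$ is not onto.
\end{thm}

\begin{proof}
Suppose that it is onto. By (\ref{eq:exact}), the class of $\tilde\sigma_0^*$ maps to zero in $\check H^2(hE;\Q)$, and hence in $\check H^2(hE;\R)$. Let $\beta$ be given by Lemma \ref{4.2}, and let $z$ be given by Proposition \ref{4.1}. Then (\ref{eq:stokes}) gives
$$1=\langle\tilde\sigma_0^*,z\rangle=\langle\beta,\partial z\rangle=0,$$
which is a contradiction.
\end{proof}

\begin{thm}\label{4.4}
$G\times\Z$ has a weak $\cZ$-structure, but it has no $\cZ$-structure.
\end{thm}

\begin{proof}
Both factors are nontrivial groups of type $F$. So the first statement is a special case of Guilbault's theorem \cite{Gu14}, quoted in the introduction.

Suppose that $(\overline{D'},Z)$ is a $\cZ$-structure on $G\times\Z$. Let $D'=\overline{D'}\setminus Z$ and $D=E\times\R$. As in the proof of Lemma \ref{3.1}, there is an equivariant proper homotopy equivalence $f:D\to D'$. The translates of each compact subset of $D'$ have diameters tending to zero. So $f$ extends to a map $hD\to\overline{D'}$, which takes $\nu D$ into $Z$ because $f$ is proper.

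Therefore the composition
$$H^3_c(D';\R)\stackrel{\cong}{\longrightarrow}H^3_c(D;\R)\longrightarrow\check H^3(hD;\R)$$
factors through $\check H^3(\overline{D'};\R)$. This group is zero, since $\overline{D'}$ is contractible. By Lemma \ref{4.2}, applied to the cell $\sigma=\tilde\sigma_0\times(0,1)$, we have $\sigma^*=\delta\beta$ for a cochain $\beta$ which tends to zero at infinity.

For an integer $r\geq1$, the chain $z\times[-r,r]$ is summable, and its coefficient on $\sigma$ is $1$. Its boundary is $z\times\{r\}-z\times\{-r\}$. By (\ref{eq:stokes}),
$$1=\langle\beta,\ z\times\{r\}-z\times\{-r\}\rangle\ \leq\ 2\,\|z\|\,\sup_c|\beta(c)|,$$
where $c$ runs over the $2$-cells of $E\times\{\pm r\}$. The right-hand side tends to zero as $r\to\infty$, which is a contradiction.
\end{proof}

\end{document}
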